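\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}

\title{Ribbon disks, instantons, and torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Many results about ribbon concordance use only that the exterior of the concordance has no 3-handles, but they are empty when the smaller knot is the unknot. We give an obstruction of this kind for ribbon disks. First, we show with instantons that once a ribbon disk has been twisted enough, a given homomorphism from its group to the binary icosahedral group survives in the exterior of every smooth slice disk for its boundary. Second, under a cohomological hypothesis, the elements detected by this homomorphism have infinite order in the group of every ribbon disk. An example shows that the second conclusion does not follow from the first together with Poincar\'e duality and the homotopy ribbon condition. We do not decide the slice--ribbon conjecture.
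\end{abstract}

\maketitle

\section{Introduction}

Write $J\leq K$ if there is a ribbon concordance from the knot $J$ to the knot $K$. Gordon introduced this relation in \cite{gordon}, and Agol showed that it is a partial order \cite{agol}. Baldwin, Hanselman, and Sivek proved that only finitely many fibered knots lie below a given knot \cite{bhs}; see also Agol--Ren \cite{agol-ren}. As pointed out in \cite{bhs}, that proof needs only that the exterior of the concordance is built from 1- and 2-handles. The same holds for the monotonicity theorems for Floer homology and representation varieties in \cite{dlvvw,miller-zemke}.

Gordon also asked whether a minimal knot lies below every knot concordant to it. For the unknot this is the slice--ribbon conjecture, which we state for links:

\begin{conjecture}\label{conj:sr}
Every smoothly slice link in $S^3$ is ribbon.
\end{conjecture}

The monotonicity theorems say nothing about this conjecture, because their conclusions are automatic when the lower end is trivial. Call a slice disk \emph{handle-ribbon} if its exterior has a handle decomposition with handles of index at most two, and \emph{homotopy ribbon} if the knot group surjects onto the group of its exterior. Then
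\[ \text{ribbon}\ \Longrightarrow\ \text{handle-ribbon}\ \Longrightarrow\ \text{homotopy ribbon}\ \Longrightarrow\ \text{slice}. \]
The obstruction of Casson and Gordon \cite{casson-gordon} uses the third condition, and that of Eisermann \cite{eisermann} uses the first. Our goal is an obstruction which uses the second in an essential way. Let $I^*\subset SU(2)$ be the binary icosahedral group, and let $\pi_K$ denote the group of a knot $K$.

\begin{theorem}\label{thm:main}
There is a ribbon knot $K\subset S^3$ with Alexander polynomial one, a surjection $\alpha:\pi_K\to I^*$, and an element $x\in\pi_K$ with $\alpha(x)\neq 1$, having the following properties.
\begin{enumerate}
\item If $W$ is the exterior of any smooth slice disk for $K$, then no element outside $\ker\alpha$ is trivial in $\pi_1(W)$.
\item If the disk is handle-ribbon, then every element outside $\ker\alpha$ has infinite order in $\pi_1(W)$.
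\item There is a finite $4$-dimensional Poincar\'e pair $(W^+,S^3_0(K))$, with $W^+$ an integer homology circle, such that $\pi_K\to\pi_1(W^+)$ is surjective, $\alpha$ factors through $\pi_1(W^+)$, and $x$ has order three in $\pi_1(W^+)$.
\end{enumerate}
\end{theorem}

Part (1) is a smooth phenomenon, since $K$ bounds a locally flat disk with group $\Z$ \cite[Theorem~11.7B]{fq}. Part (3) shows that (2) cannot be deduced from (1) using only duality and surjectivity on fundamental groups. In particular, $\alpha$ vanishes on the curves $\gamma$ below, so (1) places no restriction on them.

\begin{corollary}\label{cor:link}
Let $K$ and $x$ be as in Theorem \ref{thm:main}. If $\gamma\subset S^3\setminus K$ is any knot freely homotopic to $x^3$, then $K\cup\gamma$ is not a ribbon link.
\end{corollary}

Part (1) is an instance of a theorem about arbitrary ribbon disks. A ribbon disk $D$ with $n$ bands determines a family of ribbon disks $D_\bk$, indexed by $\bk\in\Z^n$, obtained by adding full twists where the bands pass through the minima (see \S\ref{sec:twist}). These disks all have the same group, and we write $K_\bk=\partial D_\bk$. We say that $\bk$ is \emph{large} if its entries all have the same sign and sufficiently large absolute value, where the threshold depends only on $D$ and on the homomorphism under discussion.

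\begin{theorem}\label{thm:twist}
Let $D$ be a ribbon disk with group $R$. Let $\Sigma$ be an integer homology sphere with nonzero instanton Fr{\o}yshov invariant, and let $\alpha:R\to\pi_1(\Sigma)$ be a homomorphism. If $\bk$ is large and $W$ is the exterior of any smooth slice disk for $K_\bk$, then there is a nontrivial representation $\beta:\pi_1(\Sigma)\to SU(2)$ such that the composition
\[ \pi_{K_\bk}\to R\xrightarrow{\alpha}\pi_1(\Sigma)\xrightarrow{\beta}SU(2) \]
extends over $\pi_1(W)$.
\end{theorem}

Thus one ribbon disk can bound the complexity of all smooth slice disks from below. For example:

\begin{corollary}\label{cor:rank}
For every $r$ there is a ribbon knot with Alexander polynomial one such that the group of every smooth slice disk for it has rank at least $r$.
\end{corollary}

\subsection{On the proof}
The exterior $Z_\bk$ of $D_\bk$ is a 2-handlebody, and varying $\bk$ changes only the framings of its 2-handles. We map its spine to $\Sigma\times I$ according to $\alpha$ and blow up the double points. Further blowups lower the framings as far as we please and supply a dual sphere for each 2-handle. This embeds $Z_\bk$, for large $\bk$, in a negative definite cobordism from $\Sigma$ to itself, in such a way that the complement still has fundamental group $\pi_1(\Sigma)$. The cobordism remains negative definite when $Z_\bk$ is replaced by any other slice disk exterior. A theorem of Daemi \cite{daemi} then produces the representation in Theorem \ref{thm:twist}.

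Now take $\Sigma$ to be the Poincar\'e sphere, and suppose that $S^3_0(K_\bk)$ is acyclic with coefficients in the standard representation of $I^*$. The exterior of any handle-ribbon disk is then acyclic as well, and it is homotopy equivalent to a 2-complex. A tower argument shows that torsion elements in the group of a 2-complex act trivially on any acyclic local system. This argument passes to subcomplexes, so it has no counterpart for a space which is only homologically 2-dimensional. We obtain such a space, and hence part (3) of Theorem \ref{thm:main}, from a plus construction.

\subsection{A technical result and a question}
The obstruction itself is the following.

\begin{theorem}\label{thm:obstruction}
Let $D$ be a ribbon disk with group $R$, and let $\alpha:R\to I^*$ be a surjection such that $H^1(R;\C^2_\alpha)=0$. If $\bk$ is large, then every element of $\pi_{K_\bk}$ with nontrivial image in $I^*$ has infinite order in the group of every handle-ribbon disk for $K_\bk$.
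\end{theorem}

\begin{question}\label{q:smooth}
Does Theorem \ref{thm:obstruction} fail for some smooth slice disk? In particular, is any of the links in Corollary \ref{cor:link} smoothly slice?
\end{question}

A positive answer to the second part would disprove Conjecture \ref{conj:sr}. This is where we fall short. We have not been able to realize the pair in Theorem \ref{thm:main}(3), or any pair like it, by a smooth manifold, and other invariants may show that none of these links is slice. Our results also have no bearing on the finiteness conjecture in \cite{bhs}.

\subsection{Concluding remarks}
That a definite cobordism from a homology sphere to itself may be forced to carry a flat connection was discovered by Taubes \cite[Proposition~1.7]{taubes}, and made quantitative by Daemi \cite{daemi} and by Nozaki--Sato--Taniguchi \cite{nst}. The closest precedents for Theorem \ref{thm:twist} are a remark of Levine and Lidman on homology balls bounded by $\Sigma\#{-\Sigma}$, recorded in \cite[\S1.1]{daemi}, and the theorem of Daemi--Imori--Sato--Scaduto--Taniguchi that every concordance from a non-slice quasipositive knot carries a nonabelian representation \cite{disst}. Bounds in the spirit of Corollary \ref{cor:rank} were proved for homology balls in \cite{adhlp}. The new feature of Theorem \ref{thm:twist} is that the disk group and the homomorphism can be prescribed.

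Infinite cyclic towers are due to Howie \cite{howie}. The idea of distinguishing 2-complexes from homologically 2-dimensional spaces by a character which is nontrivial on torsion belongs to the recent solutions of Wall's D(2) problem \cite{openai,bbmn}; Proposition \ref{prop:tower} is a version for local systems of any rank. Ivanov \cite{ivanov} has constructed homology circles which are counterexamples to the D(2) problem provided that Whitehead's asphericity conjecture holds. Our $W^+$ is one without that proviso (Remark \ref{rmk:d2}).

\subsection{Conventions}
Smooth slice disks and handle-ribbon disks may lie in any smooth rational homology ball with boundary $S^3$. The \emph{group} of a disk is the fundamental group of its exterior. The exterior $W$ of such a disk for $K$ is a rational homology circle with boundary $S^3_0(K)$, and $H_1(\partial W;\Q)\to H_1(W;\Q)$ is an isomorphism. For a finite complex with an orthogonal or unitary local system, homology and cohomology have the same dimension in each degree.

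\subsection{Organization}
We describe the twisted disks in \S\ref{sec:twist} and prove Theorem \ref{thm:twist} in \S\ref{sec:definite}. The tower argument and the proof of Theorem \ref{thm:obstruction} are in \S\ref{sec:tower}. In \S\ref{sec:group} we construct the group needed for the example, and in \S\ref{sec:final} we deduce Theorem \ref{thm:main} and the two corollaries.

\section{Twisted ribbon disks}\label{sec:twist}

After band slides, every ribbon disk $D\subset B^4$ is given by disjoint disks $d_0,\dots,d_n\subset S^3$ and disjoint bands $b_1,\dots,b_n$, where $b_i$ joins $\partial d_0$ to $\partial d_i$ and meets the interiors of the disks in ribbon singularities. We regard this description as part of the data of $D$. The group of $D$ has the presentation
\begin{equation}\label{eq:lot}
R=\langle t,t_1,\dots,t_n\mid t_i=g_itg_i^{-1}\rangle,
\end{equation}
where $t$ and the $t_i$ are meridians, and the word $g_i$ records the passages of $b_i$ through the disks. Every choice of words $g_i$ is realized by some choice of bands.

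Let $K=\partial D$. For $i\geq1$, let $\Lambda_i$ be a copy of $\partial d_i$ pushed slightly into $d_i$. Then $\Lambda=\Lambda_1\cup\dots\cup\Lambda_n$ is an unlink, and all linking numbers of $K\cup\Lambda$ vanish.

\begin{definition}
For $\bk=(k_1,\dots,k_n)\in\Z^n$, let $D_\bk$ be the ribbon disk obtained by giving the bundle of bands passing through each $\Lambda_i$ a total of $k_i$ full twists. We write $K_\bk$ for its boundary and $Z_\bk$ for its exterior, and we set $Z=Z_{\mathbf 0}$.
\end{definition}

\begin{lemma}\label{lem:framing}
The manifold $Z$ is obtained from $H=\natural^{n+1}(S^1\times B^3)$ by attaching $n$ two-handles. There is a universal sign $\epsilon$ such that $Z_\bk$ is obtained by adding $\epsilon k_i$ to the framing of the $i$th handle. In particular $\pi_1(Z_\bk)=R$.
\end{lemma}

\begin{proof}
The unlink $\partial d_0\cup\Lambda$ bounds standard disks $\Delta_0,\dots,\Delta_n$ in $B^4$, whose exterior is $H$. Regard these disks as the cores of 2-handles attached to a collar of $S^3$. Sliding $\Delta_0$ over each $\Delta_i$ along $b_i$ turns it into $D$, and does not change the complement of the collar and the handles. Thus the exterior of $D\cup\Delta_1\cup\dots\cup\Delta_n$ is $H$, and $Z$ is the union of $H$ with 2-handles whose cocores are $\Delta_1,\dots,\Delta_n$.

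Here $\partial H$ is the zero-surgery on $K\cup\Lambda$. Let $\mu_i$ and $\lambda_i$ be the meridian and Seifert longitude of $\Lambda_i$. The $i$th handle is attached along the surgery solid torus with meridian $\lambda_i$, and its framing is $\mu_i$. Twisting identifies the exteriors of $K\cup\Lambda$ and $K_\bk\cup\Lambda$. This identification preserves all Seifert longitudes, because the linking numbers vanish, and it changes $\mu_i$ by $k_i$ copies of $\lambda_i$. The induced diffeomorphism of $\partial H$ extends over $H$ by \cite{lp}, which proves the lemma.
\end{proof}

We will recognize ribbon disk groups by means of the following standard fact; compare \cite{levine}.

\begin{lemma}\label{lem:lot}
Suppose that $R=\langle t,z_1,\dots,z_m\mid w_1,\dots,w_m\rangle$, and that setting $t=1$ turns each $w_i$ into $z_i$ in the free group. Then $R$ is the group of a ribbon disk with meridian $t$.
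\end{lemma}

\begin{proof}
Write $w_i=z_i\prod_j(g_{ij}tg_{ij}^{-1})^{e_{ij}}$. Add generators $t_{ij}$ and relations $t_{ij}=g_{ij}tg_{ij}^{-1}$. The relator $w_i$ now expresses $z_i$ as a word in the $t_{ij}$. Eliminating the $z_i$ leaves a presentation of the form \eqref{eq:lot}.
\end{proof}

\section{Definite cobordisms and instantons}\label{sec:definite}

We begin by embedding a 2-handlebody with very negative framings in a definite cobordism, with control of the fundamental group of its complement.

\begin{lemma}\label{lem:embed}
Let $Z$ be a compact, connected, oriented $4$-manifold built from handles of index at most two, let $\Sigma$ be a closed, connected, oriented $3$-manifold, and let $\alpha:\pi_1(Z)\to\pi_1(\Sigma)$ be a homomorphism. There is an integer $N$ with the following property. If $Z'$ is obtained from $Z$ by lowering each framing by at least $N$, then for some $m$ there is an orientation-preserving embedding of $Z'$ in the interior of
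\[ X=(\Sigma\times I)\,\#\,m\CPbar \]
which induces $\alpha$, and whose complement $U=X\setminus\operatorname{int}Z'$ satisfies $\pi_1(U)\xrightarrow{\ \cong\ }\pi_1(X)$.
\end{lemma}

\begin{proof}
Let $H$ be the union of the 0- and 1-handles. Embed $H$ in the interior of $\Sigma\times I$, preserving orientation, so as to induce the composition $\pi_1(H)\to\pi_1(Z)\to\pi_1(\Sigma)$. Removing $H$ does not change the fundamental group of $\Sigma\times I$, since $H$ has a 1-dimensional spine. The attaching circles of the 2-handles therefore bound properly immersed disks $E_1,\dots,E_n$ in the complement of $\operatorname{int}H$, whose only intersections and self-intersections are transverse double points.

If we ignore the orientations of the two sheets, each double point has an oriented chart in which the sheets are the coordinate axes of $\C^2$. Blow up every double point. The proper transforms $E'_i$ are disjoint embedded disks with the same boundaries. A regular neighborhood of $H\cup\bigcup_iE_i'$ is thus obtained from $Z$ by lowering the $i$th framing by some integer $f_i$, which may be negative.

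Next blow up $j_i\geq1$ further points in the interior of each $E'_i$. The $i$th framing has now been lowered by $f_i+j_i$. Taking $N=1+\max_if_i$, we obtain every $Z'$ in the statement in this way.

By general position, $\pi_1(U)\to\pi_1(X)$ is surjective, and its kernel is normally generated by meridians of the disks. The exceptional sphere of any of the last $j_i$ blowups meets the $i$th disk transversely in one point, and it misses $H$ and the other disks. Hence every such meridian is nullhomotopic in $U$.
\end{proof}

The next statement is all the gauge theory that we need. Here $h$ is the instanton Fr{\o}yshov invariant, which satisfies $h(-\Sigma)=-h(\Sigma)$.

\begin{theorem}[{\cite[Theorems 3 and 4]{daemi}}]\label{thm:daemi}
Let $\Sigma$ be an integer homology sphere with $h(\Sigma)>0$, and let $X$ be a smooth, connected cobordism from $\Sigma$ to itself with $b_1(X)=b^+(X)=0$. Then there is a representation $\pi_1(X)\to SU(2)$ which is nontrivial on each boundary component.
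\end{theorem}

In Daemi's notation, his Theorem 4 says that $\Gamma_\Sigma(1)$ is finite. His Theorem 3 gives $\Gamma_\Sigma(1)\leq\Gamma_\Sigma(1)-\eta(X)$, where the constant $\eta(X)\geq0$ is positive unless such a representation exists.

\begin{proof}[Proof of Theorem \ref{thm:twist}]
Orient $\Sigma$ so that $h(\Sigma)>0$. If $\bk$ is large then, by Lemma \ref{lem:framing}, either $Z_\bk$ is obtained from $Z$ or $-Z_\bk$ is obtained from $-Z$ by lowering all framings by a large amount. We treat the first case; in the second, reverse the orientations of $Z_\bk$ and $W$ throughout.

Lemma \ref{lem:embed} gives a decomposition
\[ X=U\cup_MZ_\bk,\qquad M=S^3_0(K_\bk), \]
in which $X$ is negative definite, $\pi_1(U)=\pi_1(\Sigma)$, and the map $\pi_1(M)\to\pi_1(U)$ is the composition of $\pi_1(M)\to R$ with $\alpha$. Form the cobordism
\[ X'=U\cup_MW \]
from $\Sigma$ to itself. Since $H_1(U)=0$ and $H_1(M;\Q)\to H_1(W;\Q)$ is surjective, we have $b_1(X')=0$. By duality $b_3(X')=1$, and so $b_2(X')=\chi(X')$. The same is true of $X$. Both $W$ and $Z_\bk$ have Euler characteristic zero and signature zero, so additivity gives
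\[ b_2(X')=b_2(X)\quad\text{and}\quad\sigma(X')=\sigma(X). \]
Thus $X'$ is negative definite.

Theorem \ref{thm:daemi} now provides a representation of $\pi_1(X')$ whose restriction $\beta$ to $\pi_1(U)=\pi_1(\Sigma)$ is nontrivial. Its restriction to $\pi_1(W)$ is the desired extension.
\end{proof}

From now on we also write $\alpha$ for the composition of $\alpha$ with the surjection $\pi_{K_\bk}\to R$.

\begin{corollary}\label{cor:poincare}
Let $D$ be a ribbon disk with group $R$, let $\alpha:R\to I^*$ be a homomorphism, and let $\bk$ be large. If $W$ is the exterior of any smooth slice disk for $K_\bk$, then $\beta\circ\alpha$ extends over $\pi_1(W)$ for some faithful representation $\beta:I^*\to SU(2)$. In particular,
\[ \ker\big(\pi_{K_\bk}\to\pi_1(W)\big)\subset\ker\alpha. \]
\end{corollary}

\begin{proof}
The Poincar\'e sphere has fundamental group $I^*$ and nonzero Fr{\o}yshov invariant; see \cite[Theorem~6]{daemi}. The only nontrivial proper quotient of $I^*$ is $A_5$, which does not embed in $SU(2)$ because it has more than one involution. Hence every nontrivial representation $I^*\to SU(2)$ is faithful, and the result follows from Theorem \ref{thm:twist}.
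\end{proof}

\section{Torsion in two-complexes}\label{sec:tower}

This is the only section in which we use the absence of 3-handles in the unknown disk exterior.

\begin{proposition}\label{prop:tower}
Let $Y$ be a connected CW complex of dimension at most two, and let $V$ be a finite-dimensional complex representation of $\pi_1(Y)$ with $H_2(Y;V)=0$. Then every element of finite order in $\pi_1(Y)$ acts trivially on $V$.
\end{proposition}

\begin{proof}
Up to homotopy equivalence, we may take $Y$ to be a simplicial complex of dimension at most two. Suppose that $g^q=1$ with $q\geq1$, and let $P$ be a circle with a 2-cell attached by a map of degree $q$. For a suitable triangulation of $P$, there is a simplicial map $P\to Y$ carrying the generator of $\pi_1(P)$ to $g$. Let $Y_0$ be its image, a finite connected subcomplex.

Suppose that we have factored this map through a simplicial surjection $P\to Y_i$. If $b_1(Y_i)>0$, choose a connected infinite cyclic cover $\tilde Y_i\to Y_i$. The map from $P$ lifts to $\tilde Y_i$ because $\pi_1(P)$ is finite, and we let $Y_{i+1}$ be the image of a lift. The projection $Y_{i+1}\to Y_i$ is surjective. It is not injective, since the cover has no section. Thus $Y_{i+1}$ has more simplices than $Y_i$. None of these complexes has more simplices than $P$, so the process stops at some $Y_\ell$ with $b_1(Y_\ell)=0$.

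We claim that $H_2(Y_i;V)=0$ for every $i$. In a 2-complex this condition says that the boundary map on 2-chains is injective, so it passes to subcomplexes. It also passes from $Y_i$ to $\tilde Y_i$. Indeed, the boundary map on $C_2(\tilde Y_i;V)$ is given by a matrix over $\C[s^{\pm1}]$ whose value at $s=1$ is the boundary map on $C_2(Y_i;V)$. That value has full column rank, and therefore so does the matrix. This proves the claim.

Since $b_1(Y_\ell)=0$, we have $\chi(Y_\ell)\geq1$. Hence
\[ \dim V\leq\chi(Y_\ell)\dim V=\dim H_0(Y_\ell;V)-\dim H_1(Y_\ell;V)\leq\dim H_0(Y_\ell;V). \]
But $H_0(Y_\ell;V)$ is the space of coinvariants of $V$, so $\pi_1(Y_\ell)$ acts trivially on $V$. Its image in $\pi_1(Y)$ contains $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Let $V=\C^2_\alpha$ and $M=S^3_0(K_\bk)$. We have $H_0(Z_\bk;V)=0$ because $\alpha$ is surjective, and $H_1(Z_\bk;V)=0$ by hypothesis. Since $Z_\bk$ is homotopy equivalent to a 2-complex with Euler characteristic zero, it follows that $H_*(Z_\bk;V)=0$. Poincar\'e--Lefschetz duality gives $H_*(Z_\bk,M;V)=0$, and hence $H_*(M;V)=0$.

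Let $W$ be the exterior of a handle-ribbon disk for $K_\bk$. Then $\pi_{K_\bk}\to\pi_1(W)$ is surjective, so Corollary \ref{cor:poincare} shows that $\alpha$ factors through $\pi_1(W)$. Surjectivity also implies that $H_i(M;V)\to H_i(W;V)$ is onto for $i=0,1$, so these two homology groups of $W$ vanish. Now $W$ is also homotopy equivalent to a 2-complex with Euler characteristic zero, and thus $H_2(W;V)=0$. By Proposition \ref{prop:tower}, every element of finite order in $\pi_1(W)$ acts trivially on $V$, which means that it has trivial image in $I^*$.
\end{proof}

\section{A cycle of braid groups}\label{sec:group}

In this section we construct a ribbon disk group to which Theorem \ref{thm:obstruction} applies, and in which killing a perfect subgroup creates torsion.

\begin{proposition}\label{prop:group}
There is a ribbon disk with group $R$, together with surjections
\[ R\longrightarrow G\xrightarrow{\ \alpha\ }I^* \]
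and an element $x\in G$, such that:
\begin{enumerate}
\item $G$ is finitely presented, and the kernel of $R\to G$ is perfect;
\item both $x$ and $\alpha(x)$ have order three;
\item $H^1(R;\C^2_\alpha)=0$;
\item the commutator subgroup of $R$ is perfect.
\end{enumerate}
\end{proposition}

Our building block is the braid group
\[ B=\langle\sigma,\tau\mid\sigma\tau\sigma=\tau\sigma\tau\rangle. \]
This is the group of the trefoil. Its center is generated by $\delta^2$, where $\delta=\sigma\tau\sigma$, and $\langle\sigma,\delta^2\rangle$ is a peripheral subgroup. Coxeter showed that $B/\ncl{\sigma^3}$ is the binary tetrahedral group, of order $24$, and that $B/\ncl{\sigma^4}$ has order $96$ \cite{coxeter}. Let
\[ L=\ncl{\sigma^4}\quad\text{and}\quad Q=B/L. \]
The following is an instance of the odd torsion in crystallographic quotients of braid groups studied in \cite{ggo,marin}.

\begin{lemma}\label{lem:c}
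There is an element $c\in[B,B]$ whose image in $Q$ has order three and which satisfies $c^3\in[L,L]$.
\end{lemma}

\begin{proof}
The quotient of $Q$ by the central element $\delta^2$ is the $(2,3,4)$ triangle group, of order $24$. Thus $\delta^2$ has order four in $Q$, and the image $A\subset Q$ of the peripheral subgroup is a 2-group.

The $Q$-module $L/[L,L]$ is generated by the class of $\sigma^4$, which is fixed by $A$. It is therefore a quotient of the permutation module $\Z[Q/A]$. On the other hand, $L$ is the fundamental group of a cover of the trefoil exterior with $|Q/A|$ boundary tori, so the rank of $L/[L,L]$ is at least $|Q/A|$. We conclude that
\[ L/[L,L]\cong\Z[Q/A]. \]

A subgroup $C\subset Q$ of order three acts freely on $Q/A$, and hence $H^2(C;L/[L,L])=0$. The extension $B/[L,L]\to Q$ therefore splits over $C$. Let $c\in B$ represent the image of a generator of $C$ under a splitting. Then $c^3\in[L,L]$, and $c\in[B,B]$ because $H_1(B)\cong\Z$ is torsion-free.
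\end{proof}

Take two copies of $B$, with standard generators $a,b$ and $x,y$, and regard $c$ as a word in $a$ and $b$. Define
\begin{equation}\label{eq:R0}
R_0=\langle t,a,b,x,y\mid aba=bab,\ \ xyx=yxy,\ \ a=xy^{-1},\ \ x=tct^{-1}\rangle,
\end{equation}
and let $G=R_0/\ncl{x^3}$. In the abelianization the four relations become $a=b$, $x=y$, $a=0$, and $x=0$. Thus the matrix of exponent sums of the relators in $a,b,x,y$ is unimodular, and $H_1(G)\cong\Z$ is generated by $t$.

Note that in $B/\ncl{\sigma^3}$ the element $\sigma\tau^{-1}$ lies in the commutator subgroup, which is the quaternion group. It is not central, because the quotient by the center is not cyclic. Hence it has order four.

\begin{lemma}\label{lem:G}
The kernel of $R_0\to G$ is perfect, the group $G$ is normally generated by $t$, and $[G,G]$ is perfect.
\end{lemma}

\begin{proof}
Let $P_0=\ncl{x^3}\subset R_0$. By the remark above, $P_0$ contains $(xy^{-1})^4=a^4$, and hence it contains the image of $L$ from the first copy of $B$. Lemma \ref{lem:c} gives $c^3\in[P_0,P_0]$. Since $x^3$ is conjugate to $c^3$, the group $P_0$ is perfect.

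In $G/\ncl t$ we have $x=c$ and $y=a^{-1}x$. This group is therefore generated by $a$ and $b$, and so it is a quotient of the solvable group $Q$. Its abelianization is trivial, so it is trivial.

Finally, $[G,G]$ is generated by the conjugates of $a,b,x,y$ by powers of $t$. In its abelianization the braid relations give $a=b$ and $x=y$. The third relation then gives $a=0$, so that $c=0$, and the fourth gives $x=0$. The same holds for the conjugates of these elements.
\end{proof}

\begin{lemma}\label{lem:alpha}
There is a surjection $\alpha:G\to I^*$ such that $\alpha(x)$ has order three and $H^1(G;\C^2_\alpha)=0$.
\end{lemma}

\begin{proof}
View $I^*$ as a group of unit quaternions. It contains a binary dihedral subgroup of order $12$, whose six elements of order four form a regular hexagon of pure quaternions. Send $a$ and $b$ to two of these, $u$ and $v$, at angle $2\pi/3$. Then $uvu=u+v=vuv$, so this defines a surjection from $Q$ onto the binary dihedral group. Its kernel has order eight, and hence $\alpha(c)$ has order three.

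The group $I^*$ also contains a binary tetrahedral subgroup. Send $x$ and $y$ to the images of $\sigma$ and $\tau$ under an isomorphism from $B/\ncl{\sigma^3}$ to this subgroup. The elements of order four in $I^*$ form a single conjugacy class, so after a conjugation we may assume that $\alpha(xy^{-1})=\alpha(a)$. The elements of order three also form a single class, so we may choose $\alpha(t)$ to conjugate $\alpha(c)$ to $\alpha(x)$. This defines $\alpha$ on $G$. It is surjective, because the binary tetrahedral subgroup has index five and has no subgroup of order $12$.

Each copy of $B$ has nonabelian image in $SU(2)$. The central element $\delta^2$ therefore maps to $\pm1$. It cannot map to $1$, since $\delta$ would then map to $\pm1$, whereas $\delta$ conjugates $\sigma$ to $\tau$. So $\delta^2$ acts on $\C^2$ by $-1$ in both copies.

Now let $f:G\to\C^2$ be a crossed homomorphism. On either copy of $B$, the identity $f(g\delta^2)=f(\delta^2g)$ gives $f(g)=\frac12(1-g)f(\delta^2)$. Thus there are vectors $v_1,v_2$ such that $f(g)=(1-g)v_i$ on the $i$th copy. The relation $a=xy^{-1}$ gives $(1-a)(v_1-v_2)=0$. No nontrivial element of $SU(2)$ has $1$ as an eigenvalue, so $v_1=v_2$. After subtracting a coboundary we may assume that $f$ vanishes on $a,b,x,y$. The last relation then reads
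\[ 0=f(tct^{-1})=(1-x)f(t), \]
so that $f(t)=0$ as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:group}]
We alter the relators of \eqref{eq:R0} so that Lemma \ref{lem:lot} applies. Rename $a,b,x,y$ as $z_1,\dots,z_4$. Let $F$ be the free group on $t$ and the $z_i$, let $F'$ be the free group on the $z_i$, and let $p:F\to F'$ set $t=1$. Let $S=\ker(F\to G)$. Since $t$ normally generates $G$, we have $p(S)=F'$, and hence $p([S,S])=[F',F']$.

The exponent matrix is unimodular, so Nielsen transformations turn the relators of \eqref{eq:R0} into relators $r_1,\dots,r_4$ with $p(r_i)\in z_i[F',F']$. Choose $s_i\in[S,S]$ with $p(r_is_i)=z_i$, and set
\[ R=\langle t,z_1,\dots,z_4\mid r_1s_1,\dots,r_4s_4\rangle. \]
This is the group of a ribbon disk by Lemma \ref{lem:lot}, and it surjects onto $G$. The abelianization of the kernel $P$ is
\[ S\big/\ncl{r_1s_1,\dots,r_4s_4}[S,S]=S\big/\ncl{r_1,\dots,r_4}[S,S]. \]
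The right side is the abelianization of $\ker(R_0\to G)$, which vanishes by Lemma \ref{lem:G}. This proves (1). Property (2) follows from Lemma \ref{lem:alpha}. Since $P$ is perfect and acts trivially on $\C^2$, every crossed homomorphism on $R$ vanishes on $P$ and descends to $G$, so Lemma \ref{lem:alpha} also gives (3). Finally, $[R,R]$ is an extension of the perfect group $[G,G]$ by the perfect group $P$, which gives (4).
\end{proof}

\section{Slice disks, ribbon disks, and torsion}\label{sec:final}

We will use the standard fact that the Alexander polynomial of a ribbon knot is $f(t)f(t^{-1})$, where $f$ is the order of the Alexander module of a ribbon disk. In particular, it is trivial when the group of the disk has perfect commutator subgroup.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $D$, $R$, $G$, and $\alpha$ be given by Proposition \ref{prop:group}, and let $K=K_\bk$ for some large $\bk$. Then $K$ is a ribbon knot with Alexander polynomial one. Choose any lift of $x\in G$ to $\pi_K$, and call it $x$ as well. Part (1) is Corollary \ref{cor:poincare}, and part (2) is Theorem \ref{thm:obstruction}.

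For part (3), let $P=\ker(R\to G)$. This group is perfect, and it is finitely normally generated because $R$ and $G$ are finitely presented. Let $W^+$ be the Quillen plus construction on $Z_\bk$ with respect to $P$. It is a finite complex containing $Z_\bk$, its fundamental group is $G$, and the inclusion $Z_\bk\to W^+$ induces isomorphisms on homology and cohomology with coefficients in every $\Z G$-module. Thus $W^+$ is an integer homology circle, and $(W^+,S^3_0(K))$ inherits Poincar\'e--Lefschetz duality from $(Z_\bk,S^3_0(K))$. The map $\pi_K\to G$ is surjective, $\alpha$ factors through it, and $x$ has order three in $G$.
\end{proof}

\begin{remark}\label{rmk:d2}
The complex $W^+$ has no homology or cohomology above degree two with any local coefficients, so it satisfies Wall's condition D(2). It also has $H_2(W^+;\C^2_\alpha)=0$, while the torsion element $x$ acts nontrivially on $\C^2$. By Proposition \ref{prop:tower}, it is not homotopy equivalent to any 2-complex.
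\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:link}]
Suppose that $K\cup\gamma$ bounds disjoint ribbon disks. The second disk is a nullhomotopy of $\gamma$ in the exterior of the first, so $x^3=1$ in the group of a ribbon disk for $K$. This contradicts Theorem \ref{thm:main}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Take the boundary connected sum of $m$ copies of the disk in Proposition \ref{prop:group}. Its group $R_m$ is the free product of $m$ copies of $R$, amalgamated along the meridian $t$, and its Alexander module is trivial. Define $\alpha:R_m\to I^*$ by using the given surjection on each factor. Let $K$ be the boundary of a large twist of this disk, and let $M=S^3_0(K)$. Then $K$ is a ribbon knot with Alexander polynomial one.

Let $W$ be the exterior of a smooth slice disk for $K$, and suppose that $\pi_1(W)$ is generated by $d$ elements. By Corollary \ref{cor:poincare}, some $\beta\circ\alpha$ with $\beta$ faithful extends over $\pi_1(W)$. Let $V=\mathfrak{su}(2)$ be the associated adjoint local system. The group $\beta(I^*)$ fixes no nonzero vector in $V$, whereas $t$ fixes at least a line.

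Given $t$-invariant vectors $v_1,\dots,v_m$, there is a crossed homomorphism on $R_m$ equal to $g\mapsto(1-g)v_j$ on the $j$th factor. It is a coboundary only if all of the $v_j$ are equal. Since $\pi_1(M)$ surjects onto $R_m$, we obtain
\[ \dim H^1(M;V)\geq\dim H^1(R_m;V)\geq m-1. \]

Write $h_i=\dim H^i(W;V)$. Then $h_0=h_4=0$, and $\chi(W)=0$ gives $h_2=h_1+h_3$. By duality $h_3=\dim H^1(W,M;V)$, which is at most $h_1$ because $H^0(M;V)=0$. The exact sequence of the pair and duality now give
\[ m-1\leq\dim H^1(M;V)\leq h_1+h_2\leq3h_1\leq9(d-1). \]
The last inequality holds because the crossed homomorphisms on $\pi_1(W)$ form a space of dimension at most $3d$, in which the coboundaries have dimension three. Taking $m\geq9r$ yields $d\geq r$.
\end{proof}

\end{document}
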